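\documentclass[12pt]{article}
\usepackage{geometry,mathtools,amssymb,amsthm}
\let\eps\varepsilon
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Dir}{\operatorname{Dir}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Counting curves near a small set, with applications to the curved Kakeya problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

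\begin{abstract}
In 2018, Zahl, and then Katz and Rogers, bounded the number of direction-separated tubes that fit in a semi-algebraic set. Guo, Wang, and Zhang extended this bound to families of curves that satisfy Bourgain's condition. We prove that for these families the bound holds for arbitrary sets, in every dimension.

As an application, we show that a smooth non-degenerate family of curves in $\RR^n$ obeys the Kakeya maximal function estimate at dimension $n$ if and only if it satisfies Bourgain's condition. In particular, the Kakeya sets of such a family have Hausdorff dimension $n$. The family may come from a phase function of any signature, or from no phase function at all.
\end{abstract}

\section{Introduction}
The direction of a line is the point where it meets the hyperplane at infinity. For this reason, the lines in a $k$-dimensional variety have at most a $(k-1)$-dimensional set of directions. Guth \cite{G} asked for a discretized form of this fact. Zahl \cite{Z} obtained one for hypersurfaces in $\RR^4$ by discretizing a theorem of Severi, and Katz and Rogers \cite{KR} settled the general case.

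\begin{thm}[Katz--Rogers]\label{KRthm}
Let $S\subset\RR^n$ be semi-algebraic of complexity at most $E$, and let $\delta\leq\lambda\leq1$. A set of direction-separated $\delta$-tubes, each satisfying $|T\cap S|\geq\lambda|T|$, has cardinality $O_{n,E,\eps}(\delta^{1-n-\eps}\lambda^{-n}|S|)$.
\end{thm}

This theorem has been extended in two ways. Guo, Wang, and Zhang \cite{GWZ} replaced lines by the curves that arise in H\"ormander's oscillatory integral problem, under a hypothesis they called Bourgain's condition. For lines, the same bound for arbitrary sets $S$ is the Kakeya maximal function conjecture. It follows from the proof of the local smoothing conjecture recently announced by OpenAI \cite{O}. In this paper we make both extensions at once.

We first fix some notation. Let $n=d+1\geq3$. Let $X(t;m)\in\RR^d$ be a smooth function of $t\in\RR$ and $m=(\xi,a)\in\RR^d\times\RR^d$, defined on the product of an open interval and an open set. Following \cite{GGNSZ}, we always assume that $X$ is \emph{non-degenerate}: the matrices $\nabla_aX$ and $\partial_tM$ are invertible, where
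$$
M=-(\nabla_aX)^{-1}\nabla_\xi X.
$$

\begin{defn}
$X$ satisfies \emph{Bourgain's condition} if $\partial_t^2M$ is a scalar multiple of $\partial_tM$ at every point.
\end{defn}

If $\phi(x,t;\xi)$ is a H\"ormander phase function and $X$ is defined by $\nabla_\xi\phi(X,t;\xi)=a$, then $M=\nabla^2_\xi\phi$, and this is the condition of \cite{B,GWZ}. In general $M$ need not be symmetric.

Fix a compact interval $I$ and a compact parameter set $\cP$ with $I\times\cP$ in the domain of $X$. Let $\ell_m=\{(t,X(t;m))\colon t\in I\}$, and let $\Dir(\xi,a)=\xi$. We write $N_\delta$ for the $\delta$-neighborhood, $\cE_\delta$ for the $\delta$-covering number, and $L=|\log\delta|$. Our main result is the following.

\begin{thm}[Few directions near a small set]\label{main}
Suppose that $X$ satisfies Bourgain's condition. Let $K\subset\RR^n$ be any bounded set, let $0<\delta,\lambda\leq1$, and define
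$$
\Sigma=\big\{m\in\cP\colon |\{t\in I\colon (t,X(t;m))\in N_\delta(K)\}|\geq\lambda\big\}.
$$
Then for each $\eps>0$, with constants depending only on $X,I,\cP$, and $\eps$,
\begin{align}
\cE_\delta\Big(\bigcup_{m\in\Sigma}\ell_m\Big)&\lesssim\delta^{-\eps}\lambda^{-n}\cE_\delta(K),\label{fill}\\
\cE_\delta(\Dir(\Sigma))&\lesssim\delta^{1-\eps}\lambda^{-n}\cE_\delta(K).\label{directions}
\end{align}
\end{thm}

When the curves are lines, $\lambda\sim1$, and $K$ is a bounded piece of a low-degree hypersurface in $\RR^4$, \eqref{directions} is the bound $\delta^{-2-\eps}$ from \cite{Z}.

\subsection{Progress on the curved Kakeya conjecture}
Define
$$
\mathcal K_\delta f(\xi)=\sup_{a\colon(\xi,a)\in\cP}\ \delta^{-d}\int_{N_\delta(\ell_{\xi,a})}|f|,
$$
with the value $0$ if there is no such $a$. Bourgain \cite{B} and Guo, Wang, and Zhang \cite{GWZ} showed that the critical estimate for $\mathcal K_\delta$ fails for phase functions that violate Bourgain's condition. It was conjectured that this is the only way it can fail; see \cite{GWZ,N1} and \cite[Section 1.1]{GGNSZ}. We prove this conjecture.

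\begin{thm}\label{maximal}
Let $X$ be non-degenerate. Then $X$ satisfies Bourgain's condition if and only if, for all $I$, $\cP$, and $\eps>0$,
\begin{equation}\label{maxest}
\|\mathcal K_\delta f\|_{L^p(\RR^d)}\lesssim\delta^{1-n/p-\eps}\|f\|_{L^p(\RR^n)},\qquad1\leq p\leq n.
\end{equation}
\end{thm}

\begin{cor}\label{dim}
Suppose that $X$ satisfies Bourgain's condition. A set that contains a curve $\ell_{\xi,a}$ for every $\xi$ in some ball has Hausdorff dimension $n$.
\end{cor}

Under Bourgain's condition, polynomial partitioning had given dimension $7/3$ when $n=3$ and $(2-\sqrt2)n+O(1)$ in general; see the discussion in \cite{N1}. Nadjimzadah \cite{N1} reduced the sticky case of Corollary \ref{dim} to the sticky case for lines. He also found phase functions, in every dimension $n\geq3$, that satisfy Bourgain's condition but whose curves cannot be straightened by a diffeomorphism. Thus Theorem \ref{maximal} does not follow from the case of lines by a change of coordinates. In fact, the totally geodesic surfaces used in Wolff's hairbrush argument exist only for families that can be straightened \cite{GGNSZ}. In \cite{N2}, Nadjimzadah lifted many curved Kakeya problems to straight ones in higher dimension, which gives the Hausdorff dimension statement for a dense class of families. We will use his lifting, but only when $\lambda\sim1$, since it loses a large power of $\lambda$.

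\subsection{What remains open}
We do not prove the oscillatory integral estimates conjectured in \cite{GWZ}. Nor do we resolve the conjecture of Guth and Zahl \cite{GZ} that the polynomial Wolff axioms can replace direction separation. Inequality \eqref{fill} makes no use of directions, so for our families it reduces the shaded form of that conjecture to a lower bound for the volume of a union of full tubes.

\subsection{Proof sketch}
Bourgain's condition is a statement about the short arcs $\ell_m$. In Section \ref{replace} we show that it lets us continue these arcs to a hypersurface ``at infinity,'' whose points are the directions $\xi$. Up to an error $\delta$, the curves near a given curve become the lines of a complex manifold built from two affine charts. The charts are glued by a small holomorphic map $z\mapsto z+G(z)$. This is a version of Penrose's twistor construction \cite{P}; see \cite{Gr} for its role in path geometry.

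In Section \ref{conics} we pass to a $3n$-dimensional space of conics in this manifold. The double covers of a line form a copy of $\RR^3$, and the line itself appears as an axis in this $\RR^3$. Although the space of conics is curved, it carries a Hessian $H$ with two exact properties. It restricts to the Laplacian on each of these copies of $\RR^3$, and it factors as $d_Pd_Q$ for two anticommuting differentials. When $G=0$, this is the space of real sections of $\mathcal O(2)^n$ from \cite{HKLR}, and $H$ is a form of the quaternionic Hessian of Alesker \cite{A}. The $d_Pd_Q$ formalism is modeled on \cite{AV}.

In Section \ref{potentials} we construct a function $U\geq0$ with $HU\leq0$ that is at least $1$ near $K$. Integration by parts shows that $\{U\gtrapprox\lambda\}$ has size $\lessapprox\lambda^{-n}|N_\delta(K)|$, where we are ignoring powers of $L$. The $\delta$-neighborhood of a unit segment in $\RR^3$ has capacity about $1/L$, so a line that spends time $\lambda$ in $K$ has $U\gtrapprox\lambda$ along its whole length. This is proved in Section \ref{filling}, and it gives \eqref{fill}. We then obtain \eqref{directions} by lifting.

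The use of quaternionic Monge--Amp\`ere theory in this area is due to OpenAI \cite{O}; see also \cite{W}. There the space is flat, and the potentials come from solving a Dirichlet problem. Our potentials come from a control problem instead, and we use no result from \cite{O}. The case $G=0$ of our argument recovers the estimate for lines, for which we claim no novelty.

\section{A primer on quaternionic linear algebra}
Let $E=\CC^n\times\CC^n$. For $\sigma=(\alpha,\beta)\in E$, define $J\sigma=(\bar\beta,-\bar\alpha)$, so that $J^2=-1$. A \emph{$k$-form} will mean a complex alternating $k$-linear form on $E$, possibly depending on a point. For such a form, define
$$
(\cJ\Theta)(\sigma_1,\ldots,\sigma_k)=\overline{\Theta(J\sigma_1,\ldots,J\sigma_k)}.
$$
A $2$-form $\Theta$ is \emph{real} if $\cJ\Theta=\Theta$. In that case $\Theta(\sigma,J\sigma')$ is a Hermitian form, and we use it to define the eigenvalues of $\Theta$ and the relation $\Theta\geq0$. Let $\Omega$ be the real $2$-form with $\Omega(\sigma,J\sigma)=|\sigma|^2$. We identify $2n$-forms with scalars by dividing by $\Omega^n$.

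\begin{lem}\label{linalg}
A product of $n$ non-negative $2$-forms is non-negative. If $T$ is a product of $n-1$ non-negative $2$-forms and $\Xi$ is any $2$-form, then $|\Xi\wedge T|\lesssim|\Xi|\,\Omega\wedge T$. If $\Theta\geq0$ has least eigenvalue $\mu$, then $\Theta^n\leq n\mu\,\Omega\wedge\Theta^{n-1}$.
\end{lem}
\begin{proof}
The eigenspaces of a real form $\Theta$ are $J$-invariant. Hence there are $1$-forms $\theta_j$ with $\Omega=\sum_1^n\cJ\theta_j\wedge\theta_j$ and $\Theta=\sum_1^n\mu_j\cJ\theta_j\wedge\theta_j$, where the $\mu_j$ are the eigenvalues. This gives the last claim. A product of $n$ forms $\cJ\theta\wedge\theta$ is $1/n!$ times the determinant of a linear map commuting with $J$. The eigenvalues of such a map pair off as $\mu,\bar\mu$, so the determinant is non-negative. This gives the first claim. For the second, write $\Xi=\Xi_1+i\Xi_2$ with $\Xi_j$ real, and use $\pm\Xi_j\leq C|\Xi|\Omega$.
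\end{proof}

\section{Replacing the curves by a better-behaved family}\label{replace}
Fix constants $1\gg c_0\gg c_1>0$ that depend only on $n$. Write points of $\CC^n$ as $z=(\tau,y)\in\CC\times\CC^d$, and let $\mathbf e=(1,0)$. A \emph{perturbation of size $\rho$} is a holomorphic map
$$
G\colon\{1/4<|\tau|<4,\ |y|<4\}\to\CC^n,\qquad|G|\leq\rho,\qquad G(\bar z)=\overline{G(z)}.
$$
We always assume that $\rho$ is small. Let $\Pi_{\geq2}$ and $\Pi_{\leq-2}$ denote the projections of a Laurent series onto the indicated powers. On circles we use the Sobolev space $H^1$ in the angular variable. It is an algebra, and these projections are bounded on it.

For $x,v\in\RR^n$ with $|x|,|v-\mathbf e|\leq c_0$, consider the equation
\begin{equation}\label{lineeq}
\gamma(w)=x+vw+h(w),\qquad h=-\Pi_{\geq2}\,G(\gamma)\quad\text{on }|w|=2.
\end{equation}
The right side is a contraction in $h$ on a fixed small ball of $H^1$, with Lipschitz constant $O(\rho)$. Thus there is a unique small solution, and $h=O(\rho)$. The function $\gamma$ is holomorphic for $|w|<2$, is real for real $w$, and extends holomorphically in the parameters $(x,v)$. Moreover, $\gamma+G(\gamma)$ extends holomorphically to $1/2<|w|<\infty$, with at most a simple pole at $\infty$. We call $\gamma$ a \emph{$G$-line}, and we say it is \emph{admissible} if $|x|,|v-\mathbf e|\leq c_1$.

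\begin{prop}\label{normalform}
Suppose that $X$ satisfies Bourgain's condition. Let $0<\eps<1$, let $\delta$ be small, and let $\rho=\delta^\eps$. Let $\mathcal B$ be a ball of radius $c\rho$ centered in $\cP$, where $c=c(X,I,\cP)$ is small. Then there is a perturbation $G$ of size $O(\rho)$, and a map $\Psi$ from a neighborhood of fixed width of the central curve to $\RR^n$, with
$$
|z-z'|\lesssim|\Psi(z)-\Psi(z')|\lesssim\rho^{-1}|z-z'|,
$$
so that the following holds. For each $m\in\mathcal B$ there is an admissible $G$-line $\gamma_m$ and a polynomial $P_m\colon\RR\to\RR^d$ such that:
\begin{enumerate}
\item $|\Psi(t,X(t;m))-\gamma_m(w_m(t))|\leq\delta$ for $t\in I$, where $w_m\colon I\to[-c_1,c_1]$ satisfies $|w_m'|\sim1$.
\item The graph of $P_m$ over $[c_1/4,c_1/2]$ lies in $N_\delta(\gamma_m([-c_1,c_1]))$.
\item The degree and coefficients of $P_m$ are $O(1)$, and $|P_m(0)-P_{m'}(0)|\geq|\Dir m-\Dir m'|$.
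\end{enumerate}
The implicit constants depend only on $X,I,\cP$, and $\eps$.
\end{prop}
\begin{proof}
\emph{Step 1: a polynomial system.} Integrating Bourgain's condition, as in \cite{N1}, gives $M=A(m)+c(t;m)B(m)$, with $B$ invertible and $\partial_tc>0$. Move the center of $\mathcal B$ to $0$. After adding a constant to $c$ and changing $A$ accordingly, we may assume that $c\geq2/c_1$ for $t\in I$ and $m$ near $0$. After replacing $a$ by $B(0)^{-1}(a-A(0)\xi)$, we may also assume that $A(0)=0$, $B(0)=\Id$, and $|m|\leq\rho$ on $\mathcal B$.

In the coordinates $(m,t)$, the vector fields $V_i=\partial_{\xi_i}+\sum_jM_{ji}\partial_{a_j}$ span the tangent spaces to the fibers of $(m,t)\mapsto(t,X)$. Their brackets are tangent to the fibers and have no $\partial_\xi$ component, so they vanish. In the coordinates $(m,c)$ we have
$$
V_i=D_i+\mu_i\partial_c,\qquad D_i=\partial_{\xi_i}+\sum_j(A+cB)_{ji}\partial_{a_j},
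$$
for some smooth functions $\mu_i$. Using subscripts for columns, the $\partial_a$ component of $[V_i,V_j]=0$ is
$$
\mu_iB_j-\mu_jB_i=D_j(A_i+cB_i)-D_i(A_j+cB_j).
$$
Since $d\geq2$ and the columns of $B$ are independent, each $\mu_i$ is a polynomial in $c$ of degree at most two, with coefficients smooth in $m$. Thus the $V_i$ extend to all $c\in\RR$. They still commute, because their brackets are polynomial in $c$.

\emph{Step 2: two charts.} Let $e=1/c$, and define
$$
\tilde V_k=\sum_i(M^{-1})_{ik}V_i=\partial_{a_k}+e\sum_i\big((B+eA)^{-1}\big)_{ik}\big(\partial_{\xi_i}-e^2\mu_i\partial_e\big).
$$
These fields commute, and they are smooth for $|e|\leq1$ and $m$ small. Let $z=(\tau,y)$ be their first integrals, normalized by $z=(e,\xi)$ when $a=0$. Since $\tilde V_k=\partial_{a_k}$ on $\{e=0\}$, we have
\begin{equation}\label{zexp}
\tau=e+O(|m|),\qquad y=\xi-ea+O(|m|^2),\qquad z|_{e=0}=(0,\xi).
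\end{equation}
For $t\in I$, the function $z$ is constant on the fibers of $(m,t)\mapsto(t,X)$. Hence $z=\Phi(t,X(t;m))$, where $\Phi$ is a diffeomorphism defined near $\ell_0$.

We now take Taylor series in $m$. Let
$$
\cR=\RR[e,e^{-1}][[m]],\qquad\cR_+=\RR[e][[m]],\qquad\cR_-=\RR[c][[m]].
$$
Since $A(0)=0$, the coefficients of $\tilde V_k$ lie in $\cR_+$. Solving $\tilde V_kz=0$ order by order in $a$ shows that the components of $z$ lie in $\cR_+$. In the same way, the $V_i$ have first integrals $\hat c,\hat a$ with components in $\cR_-$ that equal $c,a$ when $\xi=0$. They satisfy $\hat c=c+O(|m|)$ and $\hat a=a-c\xi+O(|m|^2)$. Define
$$
\hat z=(1/\hat c,\ -\hat a/\hat c)=\big(e+O(|m|),\ \xi-ea+O(|m|^2)\big)\in\cR^n.
$$
This is a first integral of the $\tilde V_k$, and such an integral is determined by its restriction to $a=0$. Substituting $(\tau,y)$ for $(e,\xi)$ in that restriction, we get
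$$
\hat z=z+\hat G(z),\qquad\hat G\in\RR[\tau,\tau^{-1}][[y]]^n,\qquad\hat G=\big(O(|y|),O(|y|^2)\big).
$$

The equation $\hat c=0$ has a unique solution $c=c_*(m)\in\RR[[m]]$ with $c_*(0)=0$. We have $\hat c=(c-c_*)F$, where $F=1+O(|m|)$ is a unit of $\cR_-$. Let $w=1/(c-c_*)$, so that $e=w/(1+c_*w)$. In this variable, $\cR_\pm=\RR[w^{\pm1}][[m]]$. Thus $z$ has only non-negative powers of $w$, while $\hat z=wF^{-1}(1,-\hat a)$ has no powers $w^j$ with $j\geq2$. So \eqref{lineeq} holds formally.

\emph{Step 3: truncation.} Fix an integer $k>2/\eps$. Truncate $z(w;m)$ and $c_*$ at degree $k$ in $m$, and truncate $\hat G$ at degree $k$ in $y$. The resulting polynomials have bounded degrees and coefficients, uniformly in the center of $\mathcal B$. Let $S(\tau,y)=(\tau,c_1y/2\rho)$, let $\Psi=S\circ\Phi$, and let $G=S\circ\hat G_k\circ S^{-1}$, where the subscript denotes truncation. Then $G$ is a perturbation of size $O(\rho)$.

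For $|m|\leq\rho$, \eqref{zexp} gives $Sz_k(w;m)=(w,\,c_1(\xi-wa)/2\rho)+O(\rho)$. This polynomial solves \eqref{lineeq} with error $O(\rho^k)$. By the contraction property, it is within $O(\rho^k)$ of an admissible $G$-line $\gamma_m$. By Taylor's theorem, it is also within $O(\rho^k)$ of the smooth function $Sz$ for $|w|\leq c_1$. Since $\rho^k\leq\delta^2$, this proves (1).

Finally, inverting $\tau=e+O(|m|)$ expresses $y$ as a series with components in $\RR[\tau][[m]]$. By \eqref{zexp}, this series equals $\xi$ when $\tau=0$. Let $P_m(\tau)$ be $c_1/2\rho$ times its truncation at degree $k$ in $m$. Then (2) follows from Taylor's theorem, and (3) follows from $P_m(0)=c_1\xi/2\rho$.
\end{proof}

\section{The space of conics}\label{conics}
Throughout Sections \ref{conics}--\ref{filling}, $G$ is a perturbation of size $\rho$, and implicit constants depend only on $n$. These sections are valid for all $n\geq2$. For $p=(p_0,p')\in\CC\times\CC^d$, let $s=|p_0|$, and define
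$$
\cX=\{(x,p)\in\RR^n\times\CC^n\colon|x|<c_0,\ 0<s<c_0,\ |p'|<s\}.
$$
We say that a function on $\cX$ is $O_*(\rho s^{-j})$ if its derivatives of each order $i\geq0$ are $O_i(\rho s^{-i-j})$.

\subsection{Conics and their tangent vectors}
The \emph{conic} of a point $(x,p)\in\cX$ is the function
\begin{equation}\label{coniceq}
z(\zeta)=p/\zeta+x-\bar p\zeta+h(\zeta),\qquad h=-\Pi_{\leq-2}\big(G(z)|_{|\zeta|=s}\big)-\Pi_{\geq2}\big(G(z)|_{|\zeta|=1/s}\big),
\end{equation}
which is holomorphic on $s<|\zeta|<1/s$. On the two boundary circles, the first three terms take values in a fixed compact subset of the domain of $G$. The equation for $h$ is therefore a contraction in $H^1$ of the boundary, uniformly in $s$. It has a unique small solution, and $h=O(\rho)$. By uniqueness,
\begin{equation}\label{reality}
z(-1/\bar\zeta)=\overline{z(\zeta)}.
\end{equation}
Changing the radii by a factor close to $1$ does not change the solution, since it does not change the Laurent coefficients of $G(z)$. If we freeze the radii and treat $p,x,\bar p$ as independent complex variables, then the solution is holomorphic on a ball of radius $\sim s$ around each point of $\cX$.

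For $i,j\in\{0,1\}$, let $\cS^{i,j}$ be the space of holomorphic $\CC^n$-valued functions $\sigma$ on the annulus, with $H^1$ boundary values, such that $(\Id+DG(z))\sigma$ has no powers below $\zeta^{-i}$ on the inner circle and no powers above $\zeta^j$ on the outer circle. By a Neumann series, the coefficients of $\zeta^{-i},\ldots,\zeta^j$ in $\sigma$ can be prescribed freely, and they determine $\sigma$. The rest of $\sigma$ is smaller than these terms by a factor $O(\rho)$ in the boundary norm.

Differentiating \eqref{coniceq} shows that $W\mapsto Wz$ identifies the complexified tangent space of $\cX$ with $\cS^{1,1}$. By \eqref{reality}, complex conjugation of tangent vectors corresponds to $\sigma\mapsto\sigma^\dagger$, where $\sigma^\dagger(\zeta)=\overline{\sigma(-1/\bar\zeta)}$.

We identify $\cS^{1,0}$ with $E$ by writing $\sigma=\alpha/\zeta+\beta+\cdots$. Under this identification, $J\sigma=\sigma^\dagger/\zeta$. Both $\sigma$ and $\zeta\sigma$ lie in $\cS^{1,1}$. We call the corresponding complex vector fields $P_\sigma$ and $Q_\sigma$. They satisfy
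\begin{equation}\label{conj}
Q_{J\sigma}=\overline{P_\sigma},\qquad P_{J\sigma}=-\overline{Q_\sigma}.
\end{equation}
If $|\sigma|\leq1$, then the terms of $\sigma$ other than $\alpha/\zeta+\beta$ have boundary norm $O(\rho/s)$. Hence the coefficients of $\zeta$ and $\zeta^{-2}$ are $O(\rho)$. By Cauchy's estimates in the parameters,
\begin{equation}\label{nearflat}
P_\sigma=\alpha\cdot\partial_p+\beta\cdot\partial_x+O_*(\rho),\qquad Q_\sigma=\alpha\cdot\partial_x-\beta\cdot\partial_{\bar p}+O_*(\rho).
\end{equation}

\begin{lem}\label{brackets}
For fixed $\sigma,\sigma'\in E$, there are $E$-valued functions $f^0,f^1=O_*(\rho/s)$, bilinear in $\sigma$ and $\sigma'$, so that for all $\omega\in\CC$,
$$
[Q_\sigma-\omega P_\sigma,\ Q_{\sigma'}-\omega P_{\sigma'}]=Q_f-\omega P_f,\qquad f=f^0-\omega f^1.
$$
\end{lem}
\begin{proof}
Write the bracket as $W_0+\omega W_1+\omega^2W_2$, with $W_i\in\cS^{1,1}$. The field $Q_\sigma-\omega P_\sigma$ corresponds to $(\zeta-\omega)\sigma(\zeta)$. For $\omega$ in the annulus, it therefore annihilates the function $(x,p)\mapsto z(\omega)$, and so does the bracket. This says that
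$$
W_0(\zeta)+\zeta W_1(\zeta)+\zeta^2W_2(\zeta)=0.
$$
Comparing powers on the two boundary circles, we see that $f^0=W_0/\zeta$ and $f^1=W_2$ lie in $\cS^{1,0}$. The bracket equals $(\zeta-\omega)(f^0-\omega f^1)$. The bounds follow from \eqref{nearflat}.
\end{proof}

\subsection{The Hessian}
For each $\omega$, the map $\sigma\mapsto Q_\sigma-\omega P_\sigma$ identifies $E$ with a subbundle of the complexified tangent bundle. By Lemma \ref{brackets}, this subbundle is closed under brackets. Cartan's formula therefore defines an exterior derivative $d_\omega$ on forms, with $d_\omega^2=0$. The same lemma shows that $d_\omega$ is affine in $\omega$, so we can write $d_\omega=d_Q-\omega d_P$. Then
$$
d_P^2=d_Q^2=d_Pd_Q+d_Qd_P=0.
$$
The $1$-forms $d_\omega u$ span at each point. Hence $d_\omega$ is the only square-zero antiderivation with its given values on functions. By \eqref{conj}, if $|\omega|=1$ then $\cJ d_\omega\cJ^{-1}=\bar\omega d_{-\omega}$ on functions, and thus on all forms. It follows that $\cJ d_Q=d_P\cJ$ and $\cJ d_P=-d_Q\cJ$.

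\begin{defn}
For a real function $u$, define $Hu=d_Pd_Qu$ and $\cL_\sigma u=Hu(\sigma,J\sigma)$.
\end{defn}

The form $Hu$ is real, and it is \emph{closed}, in the sense that both $d_P$ and $d_Q$ annihilate it. For $|\sigma|\leq1$, \eqref{conj} gives
\begin{equation}\label{sumsq}
\cL_\sigma=P_\sigma\overline{P_\sigma}+\overline{Q_\sigma}Q_\sigma+(\text{first order})=Y_1^2+\cdots+Y_4^2+Y_0.
\end{equation}
Here $Y_1,\ldots,Y_4$ are the real and imaginary parts of $P_\sigma$ and $Q_\sigma$, and $Y_0=O_*(\rho/s)$ is a real vector field. Let $\cL^0_\sigma$ be the constant coefficient operator obtained when $G=0$. Then
\begin{equation}\label{error}
|\cL_\sigma u-\cL_\sigma^0u|\lesssim\rho\big(|\nabla^2u|+s^{-1}|\nabla u|\big).
\end{equation}
Note that $\cL^0_\sigma u\geq0$ if $u$ is convex, or if $u$ is a plurisubharmonic function of $p$ alone. The sum of $\cL_\sigma$ over an orthonormal basis of $E$ is uniformly elliptic.

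\begin{lem}[Integration by parts]\label{ibp}
There is a $2$-form $\Xi=O(\rho s^{-2})$ so that the following holds. If $u,u_1,\ldots,u_{n-1}$ are locally $C^{1,1}$, $u$ has compact support in $\cX$, and $T=Hu_1\wedge\cdots\wedge Hu_{n-1}$, then
$$
\int Hu\wedge T=\int u\,\Xi\wedge T.
$$
\end{lem}
\begin{proof}
By mollifying and using dominated convergence, we may assume that all functions are smooth. By \eqref{nearflat} and Lemma \ref{brackets}, there are $1$-forms $\theta_P,\theta_Q=O_*(\rho/s)$ such that $\int d_P\Lambda=\int\theta_P\wedge\Lambda$ and $\int d_Q\Lambda=\int\theta_Q\wedge\Lambda$ for every compactly supported $(2n-1)$-form $\Lambda$. Since $T$ is closed,
$$
\int Hu\wedge T=\int\theta_P\wedge d_Qu\wedge T=\int u\,(d_Q\theta_P-\theta_Q\wedge\theta_P)\wedge T.\qedhere
$$
\end{proof}

\subsection{Double covers of lines}
Let $R=c_0/100$, and let $\gamma$ be a $G$-line with $|x|,|v-\mathbf e|\leq2c_1$. For $(t,q)\in\RR\times\CC$ with $|t|,|q|\leq R$ and $q\neq0$, consider
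$$
z(\zeta)=\gamma(w(\zeta)),\qquad w(\zeta)=q/\zeta+t-\bar q\zeta.
$$
Let $\iota_\gamma(t,q)\in\cX$ be the point given by the coefficients of $\zeta^0$ and $\zeta^{-1}$. Expanding on $|\zeta|=1$, we find
\begin{equation}\label{iota}
\iota_\gamma(t,q)=\big(\gamma(t),\gamma'(t)q\big)+O(\rho|q|^2).
\end{equation}
As a function of $(x,v,t,q)$, this point differs from $(x+vt,vq)$ by $O(\rho)$ in $C^3$. We have $|w(\zeta)|<2$ on the annulus, and $|w(\zeta)|>1/2$ outside it. Since $\gamma+G(\gamma)$ has at most a simple pole at $\infty$, the function $z$ solves \eqref{coniceq}. It is therefore the conic of $\iota_\gamma(t,q)$.

\begin{lem}\label{restrict}
If $U$ is $C^{1,1}$ and $HU\leq0$ almost everywhere on an open set, then $U\circ\iota_\gamma$ is superharmonic for $\partial_t^2+\partial_q\partial_{\bar q}$ on the preimage of that set.
\end{lem}
\begin{proof}
Give $(t,q)$-space the structure with $n=1$ and $G=0$, whose conics are the functions $w(\zeta)$. For scalars $\alpha,\beta$, let $j(\alpha,\beta)=\gamma'(w(\zeta))(\alpha/\zeta+\beta)$. This lies in $\cS^{1,0}$, because the derivative of $\gamma+G(\gamma)$ is bounded at $\infty$. The map $j$ commutes with $J$. By the chain rule, $\iota_\gamma$ sends $P_\sigma,Q_\sigma$ to $P_{j\sigma},Q_{j\sigma}$. Thus pullback by $(\iota_\gamma,j)$ commutes with $d_\omega$ on functions. It also does so on $1$-forms, since these are locally sums of terms $u_1d_\omega u_2$. Hence for smooth $U$,
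$$
(\partial_t^2+\partial_q\partial_{\bar q})(U\circ\iota_\gamma)=HU(j\sigma,Jj\sigma),\qquad\sigma=(1,0).
$$
In general, the coefficients of $H$ are smooth and $\nabla^2U$ is bounded. The mollifications of $U$ therefore satisfy $HU\leq o(1)\Omega$ locally uniformly, and we can pass to the limit.
\end{proof}

\section{Constructing a potential}\label{potentials}
Let $\delta$ be small, let $\delta\leq\lambda\leq1$, and define
$$
\nu=\lambda L^{-6},\qquad\rho=\nu^4,\qquad\delta_0=\delta^{C_0+1},
$$
where $C_0$ is the absolute constant from Lemma \ref{capacity} below. Let
$$
\varphi_0=\frac{|x|^2+s^2}{c_0^2}+\frac{|p'|^2}{s^2}+\frac{\delta_0}{s},\qquad\cX_0=\{\varphi_0<1/5\}.
$$
For each $r<1$, the set $\{\varphi_0\leq r\}$ is a compact subset of $\cX$.

\begin{prop}\label{potential}
Let $G$ have size $\rho$. Let $0\leq b\leq1$ be a smooth function supported in $\cX_0\cap\{s\sim\delta\}$, with $|\nabla^jb|\lesssim\delta^{-j}$ for $j=1,2$. Then there is a $C^{1,1}$ function $U\geq b$ on $\cX_0$ with $|\nabla U|\leq\delta^{-O(1)}$, with $HU\leq0$ almost everywhere, and with
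\begin{equation}\label{weak}
\int_{\{U>C\nu L^2\}}s^{-2n}\lesssim\nu^{-n}\delta^{-2n}|\supp b|.
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: a background form.} We work on $\{\varphi_0<1\}$. Let $\psi=\log^2(|p|/\delta\delta_0)$. Then $0\leq\psi\lesssim L^2$ and $|\nabla^j\psi|\lesssim Ls^{-j}$ for $j\geq1$. The complex Hessian of $\psi$ is
$$
2\log(|p|/\delta\delta_0)\,\partial\bar\partial\log|p|+2\,\partial\log|p|\otimes\bar\partial\log|p|\ \geq\ 2|p|^{-1}\partial\bar\partial|p|\ \gtrsim\ |p|^{-2}\Id.
$$
By \eqref{error},
\begin{equation}\label{Hpsi}
s^{-2}\Omega\lesssim H\psi\lesssim Ls^{-2}\Omega.
\end{equation}
Each term of $\varphi_0$ is either convex or plurisubharmonic in $p$, so $H\varphi_0\geq-C\rho s^{-2}\Omega$. Therefore $\varphi=\varphi_0+\nu^2\psi$ satisfies $H\varphi\geq0$. Note that $\varphi<1/4$ on $\cX_0$.

Choose smooth convex non-decreasing functions $F_0,F_1$ with $0\leq F_0-F_1\leq1$, with $F_0=0$ and $F_1=-1$ on $(-\infty,1/4]$, and with $F_0=F_1$ on $[3/4,\infty)$. By \eqref{sumsq}, $H(F_i(\varphi))\geq0$. Define
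$$
g=\nu H\psi+H(F_0(\varphi)),\qquad\chi=F_0(\varphi)-F_1(\varphi).
$$
Then $g\gtrsim\nu s^{-2}\Omega$ and $H\chi\leq g$. Moreover $b\leq\chi\leq1$, and $\chi$ is supported in $\{\varphi_0\leq3/4\}$.

\emph{Step 2: a control problem.} Take a smooth cutoff function of $\varphi_0$ that equals $1$ on $\{\varphi_0\leq4/5\}$ and vanishes on $\{\varphi_0\geq9/10\}$. Multiply $g$, $Y_0$, and the $O_*(\rho)$ parts of $Y_1,\ldots,Y_4$ by this cutoff. This extends $g$ and $\cL_\sigma$ to all of $\RR^{3n}$. Let $\kappa\geq\nu^2$ be a smooth function on $\RR^{3n}$, of $C^2$ norm $\delta^{-O(1)}$, that equals $\nu^2s^{-2}$ on $\{\varphi_0\leq9/10\}$.

For a progressively measurable control $\sigma_r\in E$ with $|\sigma_r|\leq1$, let $Z_r$ be the diffusion with generator $\cL_{\sigma_r}$ and diffusion fields $\sqrt2Y_1,\ldots,\sqrt2Y_4$. Define
$$
u(Z_0)=\sup_\sigma\ \mathbb E\int_0^\infty\big(\kappa b-g(\sigma_r,J\sigma_r)\big)(Z_r)\,e^{-A_r}\,dr,\qquad A_r=\int_0^r\kappa(Z_{r'})\,dr'.
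$$
The control $\sigma=0$ shows that $u\geq b$. It\^o's formula, together with $\cL_\sigma\chi\leq g(\sigma,J\sigma)$ and $b\leq\chi$, shows that $u\leq\chi$. The coefficients are bounded and Lipschitz, and the discount rate is bounded below. By the dynamic programming principle \cite{FS,Li}, $u$ is a viscosity solution of
\begin{equation}\label{bellman}
\sup_{|\sigma|\leq1}\big(\cL_\sigma u-g(\sigma,J\sigma)\big)=\kappa(u-b).
\end{equation}

We claim that $u$ is $C^{1,1}$. Fix a control, and let $Z'_r,Z''_r$ be the first two derivatives of $Z_r$ with respect to $Z_0$ in a fixed unit direction. The first derivatives of the diffusion fields are $O(\rho/s)$, and those of the It\^o drift are $O(\rho/s^2)$. All of these vanish outside the support of the cutoff, and second derivatives are $\delta^{-O(1)}$. Since $\rho s^{-2}\ll\kappa$ on that support, It\^o's formula gives, up to martingale terms,
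$$
d|Z'|^4\leq\tfrac12\kappa|Z'|^4\,dr,\qquad d|Z''|^2\leq\big(\tfrac12\kappa|Z''|^2+\delta^{-O(1)}|Z'|^4\big)\,dr.
$$
Hence $\mathbb E\,e^{-A_r/2}|Z'_r|^4\leq1$ and $\mathbb E\,e^{-A_r/2}|Z''_r|^2\leq\delta^{-O(1)}r$. Also $e^{-A_r}\leq e^{-\nu^2r/2}e^{-A_{r'}/2}$ for $r'\leq r$. Differentiating under the integral sign, we see that the payoff of each control has $C^2$ norm $\delta^{-O(1)}$. Their supremum $u$ is therefore semiconvex, with $|\nabla u|\leq\delta^{-O(1)}$.

By \eqref{bellman}, the uniformly elliptic operator obtained by summing $\cL_\sigma$ over a basis is bounded above on $u$ in the viscosity sense. The same then holds in the sense of distributions \cite{I}. Together with semiconvexity, this bounds $\nabla^2u$ and proves the claim. In particular, \eqref{bellman} holds almost everywhere.

\emph{Step 3: comparing masses.} From now on we work on $\{\varphi_0<4/5\}$, where the cutoff equals $1$. This set contains $\supp u$. By \eqref{bellman}, $g-Hu\geq-\nu^2s^{-2}\Omega$ almost everywhere, and $g-Hu$ has a negative eigenvalue almost everywhere on $\{u>b\}$. For a suitable constant $C_1$, define
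$$
\Theta_0=g+C_1\nu^2H\psi,\qquad\Theta=\Theta_0-Hu.
$$
By \eqref{Hpsi}, $\Theta\geq0$, and the least eigenvalue of $\Theta$ is $O(\nu^2Ls^{-2})$ on $\{u>b\}$. Since $\Theta_0\gtrsim\nu s^{-2}\Omega$, Lemma \ref{linalg} gives
$$
\Theta^n\lesssim\nu L\ \Theta^{n-1}\wedge\Theta_0\qquad\text{a.e. on }\{u>b\}.
$$
Almost everywhere on $\{u=b>0\}$ we have $Hu=Hb$ and $s\sim\delta$, so $\Theta^n\lesssim\delta^{-2n}$ there. Define $\cI_j=\int_{\{u>0\}}\Theta^j\wedge\Theta_0^{n-j}$. We have shown that
\begin{equation}\label{topmass}
\cI_n\lesssim\delta^{-2n}|\supp b|+\nu L\,\cI_{n-1}.
\end{equation}
On the other hand, $Hu=0$ almost everywhere on $\{u=0\}$, and $0\leq u\leq1$. Lemmas \ref{ibp} and \ref{linalg} give
$$
|\cI_j-\cI_{j+1}|=\Big|\int u\,\Xi\wedge\Theta^j\wedge\Theta_0^{n-1-j}\Big|\lesssim(\rho/\nu)\,\cI_j.
$$
Thus the $\cI_j$ are all comparable. Since $\nu L$ is small, \eqref{topmass} implies
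$$
\nu^n\int_{\{u>0\}}s^{-2n}\lesssim\cI_0\lesssim\delta^{-2n}|\supp b|.
$$
On $\cX_0$, let $U=u+(\nu+C_1\nu^2)(\sup\psi-\psi)$. Then $HU=-\Theta\leq0$ and $u\leq U\leq u+C\nu L^2$, which proves \eqref{weak}.
\end{proof}

\section{Filling in lines}\label{filling}
We begin with a capacity estimate in $\RR^3$. Recall that $R=c_0/100$. We choose $c_1$ much smaller than $R/C_0$.

\begin{lem}\label{capacity}
There is an absolute constant $C_0$ so that the following holds for small $\delta$. Let $f\geq0$ be superharmonic for $\partial_t^2+\partial_q\partial_{\bar q}$ on
$$
\mathcal D=\{t^2+|q|^2<R^2,\ |q|>\delta^{C_0}\},
$$
and continuous on its closure. Let $S\subset[-R/C_0,R/C_0]$ be closed, and suppose that $f\geq1$ on $\mathcal A=S\times\{\delta\leq|q|\leq2\delta\}$. Then for $|t|\leq R/C_0$ and $\delta\leq|q|\leq2\delta$,
$$
f(t,q)\gtrsim L^{-1}\Gamma_0(t),\qquad\text{where }\Gamma_0(t)=\int_S\frac{dt'}{\delta+|t-t'|}.
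$$
\end{lem}
\begin{proof}
Let $\Gamma$ be the Newtonian potential of $\delta^{-2}1_{\mathcal A}$. Then $\Gamma\lesssim L$ everywhere, $\Gamma\sim\Gamma_0$ for $|q|\leq2\delta$, and $\Gamma\lesssim|S|/R$ on the outer boundary of $\mathcal D$. Let $\Gamma_1$ be the Newtonian potential of the measure $\Gamma_0(t)dt$ on the axis $\{q=0\}$.

The convolution of $(\delta+|t|)^{-1}$ with itself is $O(L(\delta+|t|)^{-1})$ for $|t|\leq1$. Hence $\Gamma_1\lesssim L\Gamma_0$ for $\delta\leq|q|\leq2\delta$. Since $\Gamma_0$ is essentially constant on intervals of length $\delta$, we also have $\Gamma_1\gtrsim C_0L\Gamma_0$ on $|q|=\delta^{C_0}$. Consider
$$
F=\Gamma-cL^{-1}\Gamma_1-C|S|/R,
$$
where we choose $c$ small, then $C$ large, and then $C_0$ large. This function is harmonic on $\mathcal D\setminus\mathcal A$, is at most $0$ on $\partial\mathcal D$, and is $\lesssim L$ on $\mathcal A$. By the minimum principle, $f\gtrsim F/L$ wherever $F>0$. At the points in the statement, $\Gamma_0\geq C_0|S|/3R$, so $F\gtrsim\Gamma_0$.
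\end{proof}

For $K\subset\RR^n$, let $K^*_\lambda$ be the union of the arcs $\gamma(I')$, where $\gamma$ is an admissible $G$-line and $I'\subset[-c_1,c_1]$ is a non-degenerate interval with
$$
|\{t\in I'\colon\gamma(t)\in N_\delta(K)\}|\geq\lambda|I'|.
$$

\begin{prop}\label{nikodym}
Let $\delta$ be small and let $\delta\leq\lambda\leq1$. If $G$ has size $\rho=(\lambda L^{-6})^4$, then
$$
\cE_\delta(K^*_\lambda)\lesssim L^{O(1)}\lambda^{-n}\cE_\delta(K).
$$
\end{prop}
\begin{proof}
We may assume that $K\subset B(0,10c_1)$. Choose $b$ as in Proposition \ref{potential}, equal to $1$ on
$$
\{x\in N_{10\delta}(K),\ \delta/2\leq s\leq4\delta,\ |p'|\leq s/4\},
$$
and with $|\supp b|\lesssim\delta^{3n}\cE_\delta(K)$. Let $U$ be the resulting potential. Fix a point $\gamma(t_*)\in K^*_\lambda$, with $t_*\in I'$ as above. We will show that $U\gtrsim\lambda L^{-3}$ on a subset of
$$
\cX_0\cap\{|x-\gamma(t_*)|\leq\delta,\ s\sim\delta\}
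$$
of volume $\gtrsim L^{-O(1)}\delta^{3n}$. Since $\lambda L^{-3}\gg\nu L^2$, the proposition then follows from \eqref{weak} by summing over a maximal $3\delta$-separated subset of $K^*_\lambda$.

\emph{Step 1: along the line.} Let $S$ be the closed $\delta$-neighborhood of $\{t\in I'\colon\gamma(t)\in N_\delta(K)\}$. Then $\Gamma_0(t)\gtrsim\lambda$ for $|t-t_*|\leq\delta$. Indeed, this follows from the density assumption if $|I'|\geq\delta$. Otherwise $S$ contains an interval of length $\delta$ within $3\delta$ of $t_*$.

For $y\in\RR^d$ with $|y|\leq\delta$, let $\gamma_y$ be the $G$-line obtained by adding $(0,y)$ to the parameter $x$ of $\gamma$. By \eqref{iota}, $\iota_{\gamma_y}$ maps $\overline{\mathcal D}$ into $\cX_0$, and it maps $\mathcal A$ into $\{b=1\}$. By Lemmas \ref{restrict} and \ref{capacity}, $U\gtrsim\lambda/L$ on
$$
\mathcal M=\{\iota_{\gamma_y}(t,q)\colon|y|\leq\delta,\ |t-t_*|\leq\delta,\ \delta\leq|q|\leq2\delta\}.
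$$

\emph{Step 2: away from the line.} The set $\mathcal M$ has codimension $2d$, so we must spread this bound in the normal directions. By the $C^3$ estimate following \eqref{iota}, $\mathcal M$ is part of a graph $p'=F(x,p_0)$, where $F$ is within $O(\rho)$ in $C^2$ of a complex linear function of $p_0$. Let $(x_*,p_*)=\iota_\gamma(t_*,3\delta/2)$, and use the coordinates
$$
\eta=(x-x_*,\,p_0-p_{*0})/\delta,\qquad N=(p'-F(x,p_0))/\delta\in\CC^d.
$$
For a small constant $c$, the set $\{|\eta|\leq c,\ N=0\}$ lies in $\mathcal M$. The gradient bound for $U$ now gives $U\gtrsim\lambda/L$ on $\{|\eta|\leq c,\ |N|\leq r_0\}$, where $r_0=\delta^C$. Let $r_1=L^{-2}$. On $\{|\eta|\leq c,\ r_0\leq|N|\leq r_1\}$, consider the barrier
$$
B=\frac{\log^2(r_1/|N|)}{\log^2(r_1/r_0)}-\frac{|\eta|^2}{c^2}.
$$
We have $B\leq1$ when $|N|=r_0$, and $B\leq0$ on the rest of the boundary.

At a given point, take $\sigma=(\alpha,0)$, where $\alpha=(0,\hat N)$ and $\hat N=N/|N|$. By \eqref{nearflat} and \eqref{sumsq}, $\delta^2\cL_\sigma$ is the sum of three terms: the operator $(\hat N\cdot\partial_N)(\overline{\hat N}\cdot\partial_{\bar N})$, with $\hat N$ frozen; a second order operator in $\eta$ with bounded coefficients; and an operator of order at most two with coefficients $O(\rho)$. Therefore
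$$
\delta^2\cL_\sigma B\geq\frac{1/2-O(\rho L)}{|N|^2\log^2(r_1/r_0)}-O(1)\gtrsim L^2.
$$
Since $HU\leq0$, no function $U-c'(\lambda/L)B$ with $c'>0$ has an interior minimum in a compact region on whose boundary it is strictly larger. (As in Lemma \ref{restrict}, this is justified by mollifying $U$.) Taking $c'$ small, we get $U\geq c'(\lambda/L)B$. On $\{|\eta|\leq L^{-2},\ r_0\leq|N|\leq r_1/2\}$ we have $B\gtrsim L^{-2}$. This is the required set.
\end{proof}

The hypothesis on $G$ in Proposition \ref{nikodym} prevents us from taking $\lambda$ very small. We remove this restriction by filling in the lines in several stages.

\begin{cor}\label{iterate}
Let $0<\eps<1$, let $\delta$ be small depending on $\eps$, and let $G$ have size $O(\delta^\eps)$. Let $\delta\lesssim\lambda\leq1$. Let $\tilde K$ be the union of the arcs $\gamma([-c_1,c_1])$ of those admissible $G$-lines with $|\{|t|\leq c_1\colon\gamma(t)\in N_\delta(K)\}|\geq\lambda$. Then
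$$
\cE_\delta(\tilde K)\lesssim_\eps\delta^{-O(\eps)}\lambda^{-n}\cE_\delta(K).
$$
\end{cor}
\begin{proof}
Let $\lambda_0=\delta^{\eps/5}$, so that Proposition \ref{nikodym} applies with $\lambda_0$. Let $K_0=K$ and $K_{j+1}=K_j\cup(K_j)^*_{\lambda_0}$. Fix one of the lines $\gamma$, and let $S_j=\{|t|\leq c_1\colon\gamma(t)\in N_\delta(K_j)\}$. If $S_j$ has density at least $\lambda_0$ in $[-c_1,c_1]$, then the whole arc lies in $K_{j+1}$. Otherwise, consider the maximal dyadic subintervals in which $S_j$ has density at least $\lambda_0$. They cover almost all of $S_j$, and its density in each is less than $2\lambda_0$. Hence $|S_{j+1}|\geq|S_j|/2\lambda_0$.

Thus $\tilde K\subset K_N$ for some $N=O(1/\eps)$ with $(2\lambda_0)^{-N}\leq\lambda_0^{-2}\lambda^{-1}$. Applying Proposition \ref{nikodym} $N$ times gives the result.
\end{proof}

\section{Proof of Theorem \ref{main}}
It remains to bound from below the union of the full curves. The lifting in the second half of the next proof is due to Nadjimzadah \cite{N2}. The first half is a rescaling argument of the kind used by Tao \cite{T}.

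\begin{lem}\label{lift}
Let $I_0\subset(0,\infty)$ be a compact interval. Let $\mathcal F$ be a set of polynomials $P\colon\RR\to\RR^d$ whose degrees and coefficients are at most $D$, and whose values $P(0)$ are $\delta$-separated. Let $K$ be the union of their graphs over $I_0$. Then
$$
\#\mathcal F\lesssim_{d,D,I_0}L^{O_{d,D}(1)}\delta\,\cE_\delta(K).
$$
\end{lem}
\begin{proof}
First consider lines $t\mapsto(t,a+tv)$ in $\RR^k$, with bounded $a$ and $v$ and with $\delta$-separated slopes $v$. Let $K'$ be the union of their segments over a fixed compact interval. We claim that their number is $\lesssim L^{O(1)}\delta\,\cE_\delta(K')$. After a linear change of variables and a thinning, we may assume that $|v|\leq c_1/2$ and that the slopes are $C\delta$-separated.

Apply Proposition \ref{nikodym} in $\RR^k$, with $G=0$, to the dilated set $\delta K'$. We use scale $\sim\delta^2$ and density $\sim\delta$. Each line $(t,\delta a+tv')$ with $|v'-v|\leq\delta$ spends time $\gtrsim\delta$ within $O(\delta^2)$ of $\delta K'$. Over $c_1/2\leq t\leq c_1$, these lines fill a set of volume $\gtrsim\delta^{k-1}$, and the sets for different $v$ are disjoint. The proposition bounds their total volume by $L^{O(1)}\delta^{-k}\delta^{2k}\cE_\delta(K')$. This proves the claim.

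Now apply the change of variables $(\tau,y)\mapsto(1/\tau,y/\tau^D)$. Each $P$ becomes a polynomial $\sum_{j=0}^Dp_jt^j$ with $p_D=P(0)$. Define
$$
F(t,x_0,\ldots,x_{D-1})=\Big(t,\sum_{j<D}t^jx_j\Big),\qquad F\colon\RR^{Dd+1}\to\RR^n.
$$
Set $v_{-1}=0$ and $v_{D-1}=p_D$, and let $v_0,\ldots,v_{D-2}$ range over a $\delta$-net of $[0,1]^d$. Then $F$ maps the line $x_j=p_j-v_{j-1}+tv_j$ onto the graph of the polynomial. We obtain $\sim\delta^{-(D-1)d}\#\mathcal F$ lines with $\delta$-separated slopes. Since $F$ is a submersion, the union of their segments has covering number $\lesssim\delta^{-(D-1)d}\cE_\delta(K)$. The lemma now follows from the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\delta$ is small and that $\lambda\geq\delta$, since the bounds are trivial otherwise. Cover $\cP$ by $O(\delta^{-2d\eps})$ balls $\mathcal B$ as in Proposition \ref{normalform}. It suffices to prove both estimates for $\Sigma\cap\mathcal B$, with $\delta^{-O(\eps)}$ in place of $\delta^{-\eps}$.

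Let $K'$ be the image under $\Psi$ of the part of $N_\delta(K)$ that lies in the domain of $\Psi$. Then $\cE_\delta(K')\lesssim\delta^{-n\eps}\cE_\delta(K)$. By item (1) of Proposition \ref{normalform}, each $\gamma_m$ with $m\in\Sigma\cap\mathcal B$ spends time $\gtrsim\lambda$ in $N_\delta(K')$. By Corollary \ref{iterate},
$$
\cE_\delta\Big(\bigcup_{m\in\Sigma\cap\mathcal B}\gamma_m([-c_1,c_1])\Big)\lesssim\delta^{-O(\eps)}\lambda^{-n}\cE_\delta(K).
$$
Since $\Psi^{-1}$ is Lipschitz, item (1) now gives \eqref{fill}. Items (2) and (3), together with Lemma \ref{lift}, give \eqref{directions}.
\end{proof}

\section{Curved Kakeya estimates}
\begin{proof}[Proof of Theorem \ref{maximal}]
Suppose that Bourgain's condition holds. Let $K$ be a union of $\delta$-cubes. If $\mathcal K_\delta1_K(\xi)>\lambda\gg\delta$, then some curve with direction $\xi$ spends time $\gtrsim\lambda$ in $N_{C\delta}(K)$. By \eqref{directions},
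$$
|\{\mathcal K_\delta1_K>\lambda\}|\lesssim\delta^d\cdot\delta^{1-\eps}\lambda^{-n}\cE_\delta(K)\sim\delta^{-\eps}\lambda^{-n}|K|.
$$
For $\lambda\lesssim\delta$ and $K$ non-empty, this bound is trivial. For a general $f$, replace $|f|$ by its averages over $\delta$-cubes, which only requires us to widen the tubes by a constant factor. Decomposing these averages into dyadic levels gives \eqref{maxest} for $p=n$, with a further loss of $L^{O(1)}$. The remaining exponents follow by interpolation with the trivial bound at $p=1$.

The converse goes back to \cite{B,GWZ}; see also \cite{GGNSZ}. We include a short proof. Suppose that Bourgain's condition fails at some point, which we move to $(t,m)=(0,0)$. After a linear change of $a$,
$$
M(t;0)=t\Id+t^2C+O(t^3),
$$
where the matrix $C$ is not scalar. Choose vectors with $u_2\cdot u_1=0$ and $u_2\cdot Cu_1=-1$, and let $W=u_1u_2^T$. Then
$$
\det(M(t;0)-W)=\det M(t;0)\,\big(1-u_2\cdot M(t;0)^{-1}u_1\big)=O(|t|^n).
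$$
For $|\xi|\leq\delta^{1/2}$, we have
$$
X(t;\xi,W\xi)=X(t;0)+\nabla_aX(t;0)\,(W-M(t;0))\xi+O(\delta).
$$
Let $\lambda=\delta^{1/2n}$, and let $K$ be the $\delta$-neighborhood of the union of these curves over $|t|\leq\lambda$. Each slice of $K$ has volume $\lesssim\delta^{d/2}(\lambda^n+\delta^{1/2})$, so $|K|\lesssim\delta^{d/2}\lambda^{n+1}$. But $\mathcal K_\delta1_K\gtrsim\lambda$ on a ball of radius $\delta^{1/2}$. The norm of $\mathcal K_\delta$ on $L^n$ is therefore $\gtrsim\lambda^{-1/n}$, and \eqref{maxest} fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dim}]
Exhausting the parameter domain by compact sets, we may assume that the curves with parameters in $\cP$ have a set of directions of positive outer measure. Cover the given set by balls of radius at most $2^{-j_0}$, where $j_0$ is large. Let $K_j$ be the union of those balls whose radii lie in $(2^{-j-1},2^{-j}]$. Each curve spends time $\gtrsim j^{-2}$ in some $K_j$. Hence, for some $j\geq j_0$, the directions of the curves that do so for this $j$ have outer measure $\gtrsim j^{-2}$. By \eqref{directions}, $K_j$ consists of $\gtrsim2^{j(n-2\eps)}$ balls. The Hausdorff dimension is thus at least $n-2\eps$, for every $\eps>0$.
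\end{proof}

\end{document}
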